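\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{dfn}{Definition}
\newtheorem{remark}{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\hfill$\square$\medskip}

\newcommand\C{{\mathbb C}}
\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\G{{\mathcal G}}
\newcommand\U{{\mathcal U}}
\newcommand\B{{\mathcal B}}
\newcommand\W{{\mathcal W}}
\newcommand\OO{{\mathcal O}}
\newcommand\PP{{\mathcal P}}
\newcommand\la{\lambda}
\newcommand\oo{\omega}
\newcommand\vp{\varphi}
\newcommand\ve{\varepsilon}
\newcommand\op[1]{\operatorname{#1}}

\begin{document}

\title{\bf Limits of constant mean curvature tori:\\
Approximation theorem and\\ realization of jets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine which simply connected surfaces, apart from pieces of
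spheres, are limits of pieces of immersed tori of a given constant
mean curvature in $\R^3$ or $S^3$. They are exactly those that extend
to a simply connected plane domain in conformal curvature line
coordinates. In particular, near a non-umbilic point every surface of
non-zero constant mean curvature in $\R^3$ is approximated by tori,
and every minimal surface in $S^3$ by minimal tori. The tori can be
chosen to match any finite jet of the surface exactly.%
\footnote{Keywords: constant mean curvature torus, sinh-Gordon equation,
Runge theorem, jet, loop group, spectral curve.}
\end{abstract}

\section*{Introduction}

Immersed tori of constant mean curvature (CMC) in $\R^3$ were
discovered by H.\,Wente \cite{We}. Their structure was explained by
U.\,Pinkall and I.\,Sterling \cite{PS}, N.\,Hitchin \cite{Hi} and
A.\,Bobenko \cite{Bo}: every CMC torus in $\R^3$ or $S^3$ has {\em
finite type}, so that it is given by a hyperelliptic spectral curve
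and a point of its Jacobian. The curve must satisfy transcendental
closing conditions. That these can be met for arbitrarily large genus
was shown in \cite{EKT,Ja,Ca}.

Thus the tori form countably many finite-dimensional families, while a
germ of a CMC surface depends on two functions of one variable. This
leads to the problem of finding the closure of the set of tori.
E.\,Carberry and M.\,Schmidt posed and studied it inside the space of
spectral curves of a fixed genus. The results closest to ours are the
following:
\begin{itemize}
\item[-] For $S^3$ the spectral curves of tori are dense among the
smooth spectral curves \cite{CS1}.
\item[-] For $\R^3$ they are not dense: they lie in a proper
subvariety \cite{CS2}.
\item[-] Some minimal surfaces in $\R^3$ are limits of rescaled tori
of a fixed spectral genus \cite{CKS}.
\end{itemize}

In this paper we solve the closure problem for simply connected
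surfaces that are not totally umbilic, with no bound on the genus and
no finite type assumption on the limit. The answer has the form of
Runge's theorem, with tori in the role of polynomials. Every CMC
immersion of a simply connected plane domain with constant non-zero
Hopf differential is a limit of doubly periodic ones, and a finite jet
can be kept fixed (Theorem \ref{main}). There are no other limits
(Theorem \ref{converse}). It follows that every finite jet of a CMC
surface at a non-umbilic point occurs on a torus. As far as we know,
these statements are new in both ambient spaces.

The proof of the approximation theorem has two parts. The first uses
the Weierstrass representation of \cite{DPW}. It is classical that a
potential without umbilics is equivalent to that of the cylinder by a
formal gauge transformation, which usually diverges. We first make the
potential entire and then truncate the transformation, as in
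A.\,Neishtadt's averaging with exponentially small remainder
\cite{Ne}. The remainder beats the exponential growth of the frame, and
so the dressing orbit of the cylinder is dense. This orbit and the
finite type solutions in it were studied in \cite{DW,BP}.

In the second part we close the surface. The obstruction of \cite{CS2}
disappears after two small handles are attached to the spectral curve
near the Sym point. Attaching handles is the method of \cite{EKT,Ja},
and our calculation of the differential of the period map follows the
theory of isoperiodic deformations \cite{GS,CS1,CS2}. The jet is
retained by means of a vanishing statement for syzygies.

We do not treat the hyperbolic space, nor the finer question of
\cite{CS2} about the exact closure in each fixed genus. The two facts
about loop groups that we quote are stated in Appendix \ref{A}.

\section{Surfaces and potentials}

In this section we state the results and translate them into the
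language of holomorphic potentials.

\subsection{Sinh-Gordon equation and the main theorems}

Throughout the paper either $M=\R^3$ and $H\ne0$, or $M=S^3$ and
$H\in\R$. The numbers $H$ and $k\ge1$ are fixed.

\begin{dfn}
A conformal immersion $f:\Omega\to M$ of a domain $\Omega\subset\C$ is
called {\em normalized} if it has constant mean curvature $H$ and its
Hopf differential is a non-zero constant multiple of $dz^2$. A {\em
torus} is a normalized immersion $\C\to M$ that is periodic with
respect to a lattice of rank two.
\end{dfn}

The Hopf differential of a CMC surface is holomorphic. Hence every
such surface has a normalized parametrization near a non-umbilic
point, and every immersed CMC torus has one on its universal cover.

\begin{theorem}\label{main}
Let $\Omega\subset\C$ be simply connected, $z_0\in\Omega$, and let
$f:\Omega\to M$ be normalized. Then there are tori $f_j:\C\to M$ that
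converge to $f$ with all derivatives on compact subsets of $\Omega$
and have the same $k$-jet at $z_0$ as $f$.
\end{theorem}

Let $S$ be a simply connected surface. We call an immersion $f:S\to M$
a {\em limit of tori} if $f_j\circ\vp_j\to f$ with all derivatives on
compact sets, where $f_j$ are tori and $\vp_j$ are smooth maps to
$\C$, defined on open sets exhausting $S$.

\begin{theorem}\label{converse}
Suppose $f:S\to M$ is not totally umbilic. Then $f$ is a limit of tori
if and only if $f=\tilde f\circ\vp$, where $\vp$ is a local
diffeomorphism of $S$ into a simply connected domain $\Omega\subset\C$
and $\tilde f:\Omega\to M$ is normalized.
\end{theorem}

The proofs are completed in \S\ref{S4}. We put $z_0=0$. In $\R^3$ we
rescale to $H=1$, and in $S^3$ we write $H=\cot\theta$,
$0<\theta<\pi$. After a linear change of $z$ the fundamental forms of
a normalized immersion are, respectively,
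\begin{equation}\label{forms}
\begin{aligned}
\mathrm{I}&=4e^{2\oo}|dz|^2,&
\mathrm{II}&=\mathrm{I}-4\op{Re}dz^2,\\
\mathrm{I}&=4\sin^2\!\theta\,e^{2\oo}|dz|^2,\quad&
\mathrm{II}&=\cot\theta\cdot\mathrm{I}
-4\sin\theta\op{Re}(e^{-i\theta}dz^2).
\end{aligned}
\end{equation}
In both cases the Gauss equation is
\begin{equation}\label{sg}
\oo_{z\bar z}+2\sinh2\oo=0.
\end{equation}
Let $\sigma=\op{diag}(1,-1)$,
$A=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ and
$P=\left(\begin{smallmatrix}0&e^\oo\\e^{-\oo}&0\end{smallmatrix}\right)$.
Equation (\ref{sg}) is the compatibility condition of the system
\begin{equation}\label{frame}
F^{-1}dF=\bigl(\tfrac12\oo_z\sigma+\la^{-1}P\bigr)dz
-\bigl(\tfrac12\oo_{\bar z}\sigma+\la P^T\bigr)d\bar z,
\qquad\la\in\C^*.
\end{equation}
A solution that is holomorphic in $\la$ and lies in $SU(2)$ for
$|\la|=1$ is called an extended frame. Identify $\R^3=su(2)$ and
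$S^3=SU(2)$, the squared norm being the determinant. The Sym--Bobenko
formulas \cite{Bo}
\begin{equation}\label{sym}
f=\bigl(i\la F_\la F^{-1}+\tfrac i2F\sigma F^{-1}\bigr)\big|_{\la=1},
\qquad
f=F|_{\la=e^{i\theta}}\;e^{i\theta\sigma/2}\,F^{-1}|_{\la=1}
\end{equation}
give immersions with the forms (\ref{forms}), as one checks by
differentiation. By Bonnet's theorem every normalized immersion of a
simply connected domain arises in this way, up to an isometry of $M$.

\begin{dfn}
A solution $\oo$ of {\rm(\ref{sg})} is a {\em $k$-limit} of solutions
$\oo_j$ if $\oo_j\to\oo$ uniformly on compact subsets of the domain of
$\oo$ and all $\oo_j$ have the same $k$-jet at $0$ as $\oo$.
\end{dfn}

By the interior elliptic estimates all derivatives converge too. The
frames with $F(0)=I$, and hence the immersions (\ref{sym}), then
converge and have equal $k$-jets. So to prove Theorem \ref{main} we
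must represent $\oo$ as a $k$-limit of solutions that give tori. This
can be done in several steps, since a $k$-limit of $k$-limits is a
$k$-limit.

\subsection{Holomorphic frames}

A matrix function is {\em twisted} if $g(-\la)=\sigma g(\la)\sigma$.
Let $\G$ be the group of germs of twisted holomorphic maps from a
punctured neighborhood of $\la=0$ to $SL(2,\C)$. Let $\G^+$ be the
subgroup of germs holomorphic at $0$; their values at $0$ are
diagonal. Let $\U$ consist of the germs that extend to $\C^*$ and are
unitary for $|\la|=1$. Every element of $\G$ factors uniquely
(Appendix \ref{A}) as
\begin{equation}\label{iw}
g=FB,\qquad F\in\U,\quad B\in\G^+,\quad
B(0)=\op{diag}(b,b^{-1}),\ \ b>0.
\end{equation}

\begin{dfn}
A {\em holomorphic frame} on a domain $D$ is a twisted holomorphic map
$\Phi:D\times\{0<|\la|<r\}\to SL(2,\C)$ whose {\em potential}
$\eta=\Phi^{-1}\Phi_z$ has a simple pole at $\la=0$ with residue
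$\left(\begin{smallmatrix}0&h\\1/h&0\end{smallmatrix}\right)$, $h=h(z)$.
We factor $\Phi(z)=F(z)B(z)$ as in {\rm(\ref{iw})} and put
$\oo[\Phi]=\log(b^2|h|)$.
\end{dfn}

The next statement is the construction of \cite{DPW} in our notation.

\begin{prop}\label{dpw}
{\rm(i)} If $G:D\times\{|\la|<r\}\to SL(2,\C)$ is twisted and
holomorphic, then $\oo[\Phi G]=\oo[\Phi]$.

{\rm(ii)} The function $\oo[\Phi]$ solves {\rm(\ref{sg})}. If $h$ is
constant, then $F$ is its extended frame up to a constant diagonal
factor on the right.

{\rm(iii)} If $\Phi_j\to\Phi$ locally uniformly, then
$\oo[\Phi_j]\to\oo[\Phi]$ locally uniformly.

{\rm(iv)} Every solution on a simply connected domain $\Omega\ni0$
equals $\oo[\Phi]$ for a holomorphic frame with $r=1$, $h=1$ and
$\Phi(0)\in\G^+$.
\end{prop}

\begin{proof}
If $G(z,0)=\op{diag}(\gamma,\gamma^{-1})$, then passing to $\Phi G$
replaces $h$ by $h\gamma^{-2}$ and $b$ by $b|\gamma|$, and multiplies
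$F$ by the unitary part of $G(z,0)$. This gives (i) and reduces (ii)
to the case $h=1$. In that case
$$
F^{-1}dF=B\eta B^{-1}dz-dB\,B^{-1}.
$$
At $\la=0$ the $dz$-component has the polar part $\la^{-1}P$, and the
$d\bar z$-component is regular with the value $-\frac12\oo_{\bar
z}\sigma$. The form is holomorphic on $\C^*$ and skew-Hermitian on the
unit circle. So it equals (\ref{frame}).

Claim (iii) follows from continuity of the factorization. For (iv)
take the extended frame with $F(0)=I$. By Appendix \ref{A} some
product $\Phi=FB$, with $B$ holomorphic in $|\la|<1$, is holomorphic
in $z$. It is a holomorphic frame with $\oo[\Phi]=\oo$, and
multiplication by $\op{diag}(h^{1/2},h^{-1/2})$ makes $h=1$.
\end{proof}

For a potential $\xi(\la)$ independent of $z$ we write
$\oo_\xi=\oo[e^{z\xi}]$. This solution is defined on all of $\C$. If
$s$ is an even holomorphic function with $s(0)=1$, then
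$e^{z(s-1)\xi}\in\G^+$, whence
\begin{equation}\label{scalar}
\oo_{s\xi}=\oo_\xi.
\end{equation}

\begin{prop}\label{jets}
Let $\Phi,\tilde\Phi$ be holomorphic frames with
$\Phi(0)=\tilde\Phi(0)$. Suppose $\tilde\eta-\eta$ is holomorphic near
$(z,\la)=(0,0)$ and its Taylor series has no terms of degree less than
$k$. Then $\oo[\Phi]$ and $\oo[\tilde\Phi]$ have the same $k$-jet at $0$.
\end{prop}

\begin{proof}
The matrix $Y=\Phi^{-1}\tilde\Phi=I+\sum_{j\ge1}Y_j(\la)z^j$ satisfies
$$
Y_z=[Y-I,\eta]+Y(\tilde\eta-\eta).
$$
By induction $Y_j=O(\la^{k+1-j})$ for $j\le k$. Let $G$ be the
exponential of the Taylor polynomial of $\log Y$ of degree $k$ in $z$.
Then $G$ is holomorphic at $\la=0$ and equals $I$ there. The frames
$\tilde\Phi$ and $\Phi G$ have the same $h$ and differ by
$O(z^{k+1})$. The claim follows from smoothness of the factorization
and Proposition \ref{dpw}(i).
\end{proof}

\section{Approximation by solutions of finite type}

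In this section we pass from an arbitrary potential to a constant one,
and then to a polynomial that satisfies a reality condition.

\subsection{Constant potentials}

We use the operator norm for matrices.

\begin{prop}\label{wkb}
Let $\eta=\la^{-1}A+V$, where $V(z,\la)$ is a twisted traceless
polynomial, and let $L,T>0$. For all small $r$ there is a twisted
holomorphic map $G$ from $\{|z|\le L,\ |\la|\le2r\}$ to $SL(2,\C)$,
bounded independently of $r$, such that $G(z,0)=I$ and
$$
G^{-1}\eta G+G^{-1}G_z=\la^{-1}A+R,\qquad |R|\le e^{-T/r},
$$
where $R$ is divisible by $\la^k$.
\end{prop}

\begin{proof}
A traceless matrix $X$ is the sum of the multiple $\frac12(X+AXA)$ of
$A$ and the matrix $\frac12(X-AXA)$, which anticommutes with $A$. So
consider a twisted potential $\la^{-1}A+sA+R$ with $AR=-RA$, and
suppose $|s|,|R|\le K$ for $z$ in a disc and $|\la|\le2r$, where
$rK\le1$. The matrix $W=-\frac12\la AR$ is twisted and traceless, and
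$[\la^{-1}A,W]=-R$. Therefore the gauge $e^W$ transforms the potential
to $\la^{-1}A+sA+R^+$ with
$$
|R^+|=O\bigl(|W|^2/|\la|+K|W|+|W_z|\bigr).
$$
Decrease the radius of the disc by $d$. Cauchy's inequality gives, for
each $\la$,
\begin{equation}\label{step}
\sup\nolimits_z|R^+|\le C|\la|\,(K+d^{-1})\sup\nolimits_z|R|,
\end{equation}
where $C$ is an absolute constant. Take $d=8Cr$. If $8CrK\le1$, the
factor in (\ref{step}) is at most $\frac12$. We add the $A$-component
of $R^+$ to $sA$ and repeat.

We make $N=\lceil2T/r\rceil$ steps. For small $r$ the total loss of
radius is at most $16CT+1$, a number independent of $r$ and $V$. So we
start on the disc $|z|\le L+16CT+1$ and let $K$ be twice the maximum
of $|V|$ on it for $|\la|\le1$. The remainders decrease geometrically.
Hence the bounds $|s|,|R|\le K$ persist and the product of the gauges
is bounded. The last remainder does not exceed $2^{-N}K$, and by
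(\ref{step}) it is divisible by $\la^N$.

Finally the gauge $\exp(-A\int_0^zs\,dz)$ removes the term $sA$. It
equals $I$ at $\la=0$, because $s$ is odd in $\la$. It multiplies the
bound on the remainder by at most $e^{2KL}$, and
$2^{-N}Ke^{2KL}\le e^{-T/r}$ for small $r$.
\end{proof}

\begin{theorem}\label{const}
Every solution $\oo$ on a simply connected domain $\Omega\ni0$ is a
$k$-limit of solutions $\oo_\xi$ with constant potentials.
\end{theorem}

\begin{proof}
Take $\Phi$ from Proposition \ref{dpw}(iv). Its potential is
$\la^{-1}A+V$ with $V$ holomorphic on $\Omega\times\{|\la|<1\}$.
Expand $V$ in $\la$ and apply Runge's theorem to the coefficients. We
see that $V$ is a locally uniform limit of twisted traceless
polynomials with the same $k$-jet at $(0,0)$. Integrate these
potentials with the initial value $\Phi(0)$. By Propositions
\ref{dpw}(iii) and \ref{jets} we may thus assume that $V$ is a
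polynomial and $\Omega=\C$.

Fix $L$ and apply Proposition \ref{wkb} with $T=4L+1$. Put
$\Psi=\Phi G$ and $\tilde\Psi=\Psi(0)e^{zA/\la}$. Since
$\Psi(0)\in\G^+$, we have $\oo[\tilde\Psi]=\oo_\xi$ with
$\xi=\la^{-1}\Psi(0)A\Psi(0)^{-1}$. By Proposition \ref{jets} this
solution has the same $k$-jet as $\oo[\Psi]=\oo$.

The matrix $Y=\Psi^{-1}\tilde\Psi$ satisfies $Y_z=\la^{-1}[Y-I,A]-RY$
and $Y(0)=I$. For $|z|\le L$ and $r/2\le|\la|\le2r$ Gronwall's
inequality yields
$$
|Y-I|\le Le^{-T/r}e^{(4/r+1)L}=Le^Le^{-1/r}.
$$
Write $\Phi=FB$ as in (\ref{iw}). The factor $B$ does not depend on
$r$ and is bounded for $|z|\le L$, $|\la|\le\frac12$. Then
$\tilde\Psi=Fg\,BG$, where $g=BGY(BG)^{-1}$ equals $I+O(e^{-1/r})$ on
the above annulus. By Proposition \ref{near} of the Appendix
$g=F_1B_1$ with $B_1(0)=I+O(e^{-1/r})$. The factorization of
$\tilde\Psi$ is $(FF_1)(B_1BG)$, and so $\oo_\xi-\oo=O(e^{-1/r})$
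uniformly for $|z|\le L$.
\end{proof}

\subsection{Real polynomial potentials}\label{S22}

Put $\nu=\la^2$. Let $\PP_d$ be the space of complex polynomials in
$\nu$ of degree at most $d$, with the involution
$p^\sharp(\nu)=\nu^d\,\overline{p(1/\bar\nu)}$. We call $p\in\PP_d$
{\em real} if $p^\sharp=p$.

\begin{dfn}
Let $g$ be odd. A {\em pair of genus $g$} consists of a real
$\alpha\in\PP_{g-1}$ and of $\beta\in\PP_g$ with
$\beta(0)\beta^\sharp(0)\ne0$. Its potential and spectral polynomial are
$$
\xi=c\begin{pmatrix}i\alpha&\la^{-1}\beta\\
-\la^{-1}\beta^\sharp&-i\alpha\end{pmatrix},\qquad
a=\nu\alpha^2+\beta\beta^\sharp\in\PP_{2g},
$$
where $c^2\beta(0)\beta^\sharp(0)=-1$.
\end{dfn}

When the pair varies, we choose $c$ continuously. The polynomial $a$
is real, and on the unit circle $\nu^{-g}a=|\alpha|^2+|\beta|^2$. The
matrix $X=c^{-1}\la^{1-g}\xi$ is twisted, lies in $su(2)$ for
$|\la|=1$, and has $\det X=\nu^{-g}a$. Define
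$$
J(\alpha,\beta)=(\alpha/\beta,\ \beta^\sharp/\beta)\bmod\nu^k\ \in\C^{2k}.
$$

\begin{remark}\label{rkJ}\rm
Suppose two pairs, possibly of different genera, have the same $J$,
and the residues of their potentials are close. Then
$\xi'=s\xi+O(\la^{2k-1})$ with an even function $s$. Both residues
have determinant $-1$, so $s(0)^2=1$ and hence $s(0)=1$. By
(\ref{scalar}) and Proposition \ref{jets} the two solutions have the
same $k$-jet.
\end{remark}

We call a pair {\em regular} if $\beta,\beta^\sharp$ are coprime and
the map $(a,J)$, with values in $\R^{2g+1}\times\C^{2k}$, is a
submersion at this pair.

\begin{prop}\label{reg}
Let $g\ge12k$. Every pair of genus $g$ is a limit of regular pairs
with the same $\alpha,\beta,\beta^\sharp$ modulo $\nu^k$.
\end{prop}

\begin{proof}
Regard $\alpha,\beta,\gamma=\beta^\sharp$ for a moment as independent
complex polynomials whose $k$ lowest and $k$ highest coefficients are
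prescribed. They form a complex affine space, and the pairs in
question constitute a real form of it. So a non-empty Zariski open
condition holds for a dense set of such pairs.

One such condition is that $\beta,\gamma$ be coprime. Another is the
absence of non-zero relations
\begin{equation}\label{syz}
2\nu\alpha f_1+\gamma f_2+\beta f_3=0,\qquad
f_1\in\PP_{2k-2},\quad f_2,f_3\in\PP_{2k-1}.
\end{equation}
To satisfy it, let the free parts of $\alpha,\beta,\gamma$ be
$\nu^{3k},\nu^{6k},\nu^{9k}$. Their contributions to (\ref{syz})
occupy disjoint ranges of exponents, which the prescribed parts do not
reach. Hence all $f_j$ vanish.

Assume both conditions. Then $(2\nu\alpha,\gamma,\beta)$ defines a
surjection $\OO(-g-1)\oplus\OO(-g)^2\to\OO$ on $\C P^1$. Its kernel is
$\OO(-d_1)\oplus\OO(-d_2)$ with $d_1+d_2=3g+1$. The second condition
says that $d_1,d_2\ge g+2k$, and so $d_1,d_2\le2g-2k+1$. Thus the
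kernel twisted by $2g-2k$ has no first cohomology. This means that the
left-hand side of (\ref{syz}) maps
$\PP_{g-1-2k}\oplus\PP_{g-2k}^2$ onto $\PP_{2g-2k}$.

Pass to real parts. The variations of the pair for which
$\dot\alpha,\dot\beta,\dot\beta^\sharp$ vanish modulo $\nu^k$ keep $J$
fixed and give every real $\dot a$ divisible by $\nu^k$. On the other
hand, $\alpha,\beta,\beta^\sharp$ can be varied independently modulo
$\nu^k$. Since $a=\beta^2\bigl(\nu(\alpha/\beta)^2+\beta^\sharp/\beta\bigr)$,
this gives arbitrary variations of $J$ and of $a\bmod\nu^k$. So
$(a,J)$ is a submersion.
\end{proof}

\begin{cor}\label{fin}
Every solution on a simply connected domain $\Omega\ni0$ is a
$k$-limit of solutions given by regular pairs.
\end{cor}

\begin{proof}
By Theorem \ref{const} it suffices to treat $\oo_\xi$. Truncating the
Laurent series of $\xi$, we may assume that its entries are $\pm
i\alpha_0$, $\la^{-1}\beta_0$, $-\la^{-1}\gamma_0$, with polynomials
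$\alpha_0,\beta_0,\gamma_0$ in $\nu$. For large odd $g$ put
$\alpha=\alpha_0+\alpha_0^\sharp$ in $\PP_{g-1}$ and
$\beta=\beta_0+\gamma_0^\sharp$ in $\PP_g$. Then
$\beta^\sharp=\gamma_0+\beta_0^\sharp$ and we can take $c=1$. As
$g\to\infty$, the added terms vanish at $0$ to high order and tend to
zero on compact subsets of the unit disc. Apply Propositions
\ref{dpw}(iii), \ref{jets} and \ref{reg}.
\end{proof}

\section{Spectral curves}

In this section we show that a generic spectral curve of genus $g$ is
a degenerate limit of spectral curves of tori of genus $g+2$.

\subsection{Differentials with imaginary periods}

Let $\W_g$, $g\ge0$, be the connected manifold of tuples
$w=(w_1,\dots,w_g)$ of distinct points of the punctured unit disc. Put
$$
a_w(\nu)=\prod(\nu-w_j)(1-\bar w_j\nu),
$$
and let $\Sigma_w$ be the compact curve $y^2=\nu a_w(\nu)$ of genus
$g$. The words even and odd will refer to the involution $y\mapsto-y$.
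The antiholomorphic involution
$\rho(\nu,y)=(1/\bar\nu,\ \bar y/\bar\nu^{g+1})$ fixes the points over
the unit circle. For a real $b\in\PP_{g+1}$ consider the differential
$$
\Theta_b=\frac{b(\nu)\,d\nu}{\nu y}.
$$
It is odd, it has at most double poles at $0,\infty$ with no residues,
and $\rho^*\Theta_b=-\overline{\Theta_b}$.

Join $w_j$ to $1/\bar w_j$ by disjoint arcs in $\C^*$, each symmetric
in the unit circle and crossing it once. Their preimages are
independent cycles $A_1,\dots,A_g$ with $\rho A_j=-A_j$. So the
$A$-periods of $\Theta_b$ are real. Since $\rho$ reverses the
intersection form, both of its eigenspaces in $H_1(\Sigma_w,\R)$ have
dimension $g$. Therefore the $A$-periods vanish if and only if all
periods are imaginary.

Denote by $\B_w$ the space of real $b$ with this property. If
$b\in\B_w$ and $b(0)=0$, then $\Theta_b$ is holomorphic with imaginary
periods, whence $b=0$. By counting dimensions,
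\begin{equation}\label{iso}
b\mapsto\Bigl(b(0),\ \int_{A_1}\Theta_b,\ \dots,\ \int_{A_g}\Theta_b\Bigr)
\in\C\times\R^g
\end{equation}
is an isomorphism on the real polynomials. Thus $\B_w$ is a real
plane, which depends real-analytically on $w$, and its non-zero
elements have degree exactly $g+1$. A rotation of all $w_j$ rotates
the roots of these elements. We denote by $b_1,b_2$ a basis of $\B_w$.
It is linearly independent over $\C$ as well, so its Wronskian
$b_1b_2'-b_2b_1'$ is a non-zero polynomial.

For $g\ge1$ put $p_j=\int_{w_1}\Theta_{b_j}$. This function is defined
and odd modulo periods. Its real part is single-valued and odd, and
changes sign under $\rho$. So $p_j$ is imaginary over the unit circle.

\begin{dfn}
We call $w$ {\em generic} if $b_1,b_2$ are coprime and their Wronskian
does not vanish at $\nu=1$. We call $w$ {\em special} if
$\gcd(b_1,b_2)=\nu-1$. We call $w$ {\em closing} if for some basis all
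periods of $\Theta_{b_1},\Theta_{b_2}$ lie in $2\pi i\Z$ and, for
$j=1,2$,
$$
\begin{aligned}
&p_j(1)\in2\pi i\Z,\quad b_j(1)=0&&\text{if }M=\R^3,\\
&p_j(1)\in2\pi i\Z,\quad p_j(e^{2i\theta})\in2\pi i\Z\quad&&\text{if }M=S^3.
\end{aligned}
$$
\end{dfn}

These are the closing conditions of \cite{Hi,Bo}. Let us check that
they suffice.

\begin{prop}\label{close}
If a pair has the spectral polynomial $\kappa a_w$, where $\kappa>0$
and $w$ is closing, then the immersion given by $\oo_\xi$ is a torus.
\end{prop}

\begin{proof}
The matrix $X$ of \S\ref{S22} satisfies $X^2=m^2I$, where
$m=i\sqrt\kappa\,y\,\nu^{-(g+1)/2}$. Put
$$
U_j=\cosh p_j\cdot I+\frac{\sinh p_j}m\,X.
$$
The function $\sinh p_j$ is single-valued and odd, so it vanishes at
the zeros of $m$, which are simple. Hence both coefficients are
holomorphic functions of $\nu\in\C^*$. On the unit circle $p_j/m$ is
real and $U_j=\exp(p_jX/m)$ is unitary. Thus $U_j\in\U$.

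Near $\nu=0$ the function $p_j$ differs from the odd primitive of
$\Theta_{b_j}$ by an element of $\pi i\Z$. This primitive has a simple
pole, while $m$ has a pole of order $g$. Consequently
$U_j=\pm\exp\bigl((\tau_j+O(\la^2))\xi\bigr)$, where $\tau_j$ is a
fixed non-zero multiple of $b_j(0)$. By (\ref{iso}) the numbers
$\tau_1,\tau_2$ are independent over $\R$.

We get $e^{(z+\tau_j)\xi}=\pm U_je^{z\xi}G_j$ with $G_j\in\G^+$ and
$G_j(0)=I$. By uniqueness in (\ref{iw}), $F(z+\tau_j)=\pm U_jF(z)$.
For $M=\R^3$ we have $U_j=I+O((\la-1)^2)$. For $M=S^3$ we have $U_j=I$
at $\la=1$ and at $\la=e^{i\theta}$. In both cases (\ref{sym}) gives
$f(z+\tau_j)=f(z)$.
\end{proof}

\subsection{Period map}

\begin{prop}\label{period}
Every special $w\in\W_g$, $g\ge1$, is a limit of closing ones.
\end{prop}

\begin{proof}
Triples $(w,b_1,b_2)$ form a manifold of dimension $2g+4$. Choose a
basis $C_1,\dots,C_g$ of the lattice of $\rho$-invariant cycles. The
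period over a cycle $C$ is half of the period over $C+\rho C$, so all
periods are half-integer combinations of those over the $C_l$. Near
the given triple consider the map to $\R^{2g+4}$ whose components are,
for $j=1,2$,
$$
-i\int_{C_l}\Theta_{b_j},\qquad-ip_j(1),\qquad
\begin{cases}b_j(1)&\text{if }M=\R^3,\\
-ip_j(e^{2i\theta})&\text{if }M=S^3.\end{cases}
$$
We claim that it is a local diffeomorphism. Granting this, we move the
triple slightly so that all components lie in $\pi\mathbb Q$, keeping
$b_j(1)=0$ if $M=\R^3$. It then remains to multiply the basis by an
integer.

Take a vector in the kernel of the differential, and denote by a dot
the derivative along it at fixed $\nu$. All periods are stationary, so
$\dot p_j$ is a single-valued odd meromorphic function. At $0$ and
$\infty$ it has at most simple poles. Near a root $e$ of $a_w$ the
function $p_j$ is holomorphic in $\sqrt{\nu-e}$, whence
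\begin{equation}\label{dot}
\dot p_j=-\dot e\,\frac{dp_j}{d\nu}+O(1).
\end{equation}
Therefore $\dot p_j=c_j/y$ with $c_j\in\PP_{g+1}$. The remaining
conditions on the vector say that $c_j$ has a double zero at $1$ if
$M=\R^3$, and zeros at $1$ and $e^{2i\theta}\ne1$ if $M=S^3$.

By (\ref{dot}) the rational function
$$
\dot p_1\frac{dp_2}{d\nu}-\dot p_2\frac{dp_1}{d\nu}
=\frac{c_1b_2-c_2b_1}{\nu^2a_w}
$$
is $O(|\nu-e|^{-1/2})$, and so has no pole at $e$. Hence
$c_1b_2-c_2b_1=Qa_w$ with $\deg Q\le2$. Since $b_1(1)=b_2(1)=0$, the
polynomial $Q$ has three zeros counted with multiplicity. Thus $Q=0$.

The polynomials $b_j/(\nu-1)$ are coprime and have degree $g$. It
follows that $c_j=\ell\,b_j/(\nu-1)$ with one polynomial $\ell$ of
degree at most one. It inherits the two zeros of $c_1,c_2$, so
$\ell=0$ and $\dot p_j=0$. At every root $e$ one of the $b_j$ does not
vanish, so $dp_j/d\nu$ is unbounded and (\ref{dot}) gives $\dot e=0$.
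Then also $\dot b_j=0$.
\end{proof}

\subsection{Attaching two handles}

We use the coordinate $x=i(1-\nu)/(1+\nu)$, which is real on the unit
circle and vanishes at $\nu=1$. Fix $w\in\W_g$, a real point $x_1$ and
a small disc $\Delta$ around it, and choose the arcs away from
$\Delta$. On one sheet over $\Delta$ we have
$(\Theta_{b_1},\Theta_{b_2})=i\,dq$, where $q=(q_1,q_2)$ is real for
real $x$. The zeros of $q'$ are the common roots of $b_1,b_2$. The
zeros of $q'\wedge q''=\det(q',q'')$ are the roots of the Wronskian,
with the same multiplicities.

We add two branch points $x_0\pm i\sqrt\delta$, where $x_0$ is real
and close to $x_1$ and $\delta>0$ is small. This gives a point $\tilde
w\in\W_{g+1}$. Put $t=x-x_0$.

\begin{prop}\label{handle}
The plane $\B_{\tilde w}$ has a basis $\tilde b_1,\tilde b_2$ that is
analytic in $(x_0,\delta)$ near $(x_1,0)$ and equals $(1+\nu)t\,b_j$
for $\delta=0$. In $\Delta$ the vector $(\tilde b_1,\tilde b_2)$ is a
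nowhere vanishing multiple of
\begin{equation}\label{n}
n=t\phi+(t^2+\delta)\phi'.
\end{equation}
Here $\phi$ is holomorphic in $x$, analytic in $(x_0,\delta)$, real
for real $x$, and $t\phi=q(x)-q(x_0)$ for $\delta=0$.
\end{prop}

\begin{proof}
Up to a real constant factor, $\tilde y=y(1+\nu)\sqrt{t^2+\delta}$.
Outside a smaller disc the root has a single-valued branch, which is
analytic in $(x_0,\delta)$ and equals $t$ for $\delta=0$. We represent
the new cycle $A_{g+1}$ by $\partial\Delta$. Then the map (\ref{iso})
for $\tilde w$ is analytic in $(x_0,\delta)$ across $\delta=0$.

For $\delta=0$ the last period is a residue. It vanishes exactly when
$\tilde b=(1+\nu)t\,b$ with a real $b\in\PP_{g+1}$, and then the other
periods are those of $\Theta_b$. So the map (\ref{iso}) remains an
isomorphism, and the first claim follows.

For $\delta>0$ the part of the new curve over $\Delta$ is an annulus,
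on which $\Theta_{\tilde b_j}$ is exact. Its odd primitive has the form
$i\sqrt{t^2+\delta}\,\phi_j$ with $\phi_j$ holomorphic in $\Delta$.
This primitive is unique, so $\phi_j$ is real for real $x$.
Differentiation gives (\ref{n}). On $\partial\Delta$ the constant of
integration is determined by $\oint\phi_j\,dx=0$, since $\oint
dx/\sqrt{t^2+\delta}=2\pi i$. Hence $\phi$ is analytic in
$(x_0,\delta)$ on $\partial\Delta$ and, by Cauchy's formula, inside.
For $\delta=0$ we get $d(t\phi)=dq$.
\end{proof}

In particular, at $t=\delta=0$ we have
\begin{equation}\label{phi}
\phi=q'(x_0),\qquad\phi'=\tfrac12q''(x_0).
\end{equation}

\begin{theorem}\label{curves}
The generic points are dense in $\W_g$. For every generic $w$ there
are closing points $(w^{(l)},u_l,v_l)\in\W_{g+2}$ that converge to
$(w,1,1)$.
\end{theorem}

\begin{proof}
We start with the second claim. The first handle will create an
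inflection point of the plane curve $q$, and the second will turn it
into a zero of $q'$.

{\bf 1.} Attach a handle with $x_0=x_1=0$ and $\delta=\ve^2$. By
(\ref{phi}) the vectors $\phi,\phi'$ are independent in a fixed disc
around $0$ for all small $\ve$. Since $t$ and $t^2+\delta$ do not
vanish together, $n\ne0$ in this disc. Outside it $\tilde b_1,\tilde
b_2$ have no common root, because their limits have none. So they are
coprime. Next,
$$
n\wedge n'=(2t^2-\delta)\,\phi\wedge\phi'
+t(t^2+\delta)\,\phi\wedge\phi''+(t^2+\delta)^2\phi'\wedge\phi''.
$$
Substitute $t=\ve s$ and divide by $\ve^2$. As $\ve\to0$, the result
converges locally uniformly to $(s^2-\frac12)\,q'(0)\wedge q''(0)$.
Thus the new Wronskian has a simple real root near $x=\ve/\sqrt2$.

{\bf 2.} Fix a small $\ve$. Now let $q$ refer to the curve of genus
$g+1$ just obtained, and let $x_1$ be this root. We have
$q'(x_1)\ne0$, and may assume $q_1'(x_1)\ne0$. Attach a second handle
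and consider the equations
$$
n_1=0,\qquad\phi\wedge\phi'=0
$$
for the real unknowns $(t,x_0)$. For $\delta=0$ they have the solution
$(0,x_1)$. By (\ref{n}) and (\ref{phi}) the Jacobian matrix there is
triangular, with the non-zero diagonal entries $q_1'(x_1)$ and
$\frac12(q'\wedge q'')'(x_1)$. So there is a nearby solution for small
$\delta>0$. At this solution $n$ is proportional to $\phi$, while
$n_1=0$ and $\phi_1\ne0$. Hence $n=0$.

We have found a common root $\nu_*$ of $\tilde b_1,\tilde b_2$ on the
unit circle. Near $x_1$ the polynomial $\tilde b_1$ has only one root,
counted with multiplicity. Away from $x_1$ there are no common roots,
as in step 1. Rotate all branch points by $\nu_*^{-1}$. We get a
special point of $\W_{g+2}$, which is arbitrarily close to $(w,1,1)$
if $\ve$ and then $\delta$ are small. Now apply Proposition
\ref{period}.

{\bf 3.} The non-generic points form the zero set of a real-analytic
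function on the connected manifold $\W_g$. So it suffices to find one
generic point for each $g$. For $g=0$ the basis is $1+\nu$, $i(1-\nu)$,
and the conditions hold. Step 1 produces from a generic point of
$\W_g$ a point of $\W_{g+1}$ with a coprime basis. A suitable rotation
makes it generic.
\end{proof}

\section{Limits of tori}\label{S4}

Here we prove the two main theorems and draw some consequences.

\subsection{Approximation theorem}

\begin{proof}[Proof of Theorem \ref{main}]
By Corollary \ref{fin} it suffices to treat the solution $\oo_\xi$ of
a regular pair $(\alpha,\beta)$. Put $J_0=J(\alpha,\beta)$. As
$\beta,\beta^\sharp$ are coprime, $\beta$ has no roots on the unit
circle, and $\nu^{-g}a>0$ there. Since $(a,J)$ is a submersion, we can
perturb $a$ while keeping $J$. So by Remark \ref{rkJ} and Theorem
\ref{curves} we may assume that $a=\kappa a_w$ with $\kappa>0$ and $w$
generic.

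In the manifold of pairs with this spectral polynomial choose a small
closed $4k$-dimensional ball $E$ centered at $(\alpha,\beta)$, which
$J$ maps diffeomorphically onto a ball centered at $J_0$. Take the
closing points from Theorem \ref{curves}. Put $\hat u_l=u_l/|u_l|$,
$\hat v_l=v_l/|v_l|$ and
$$
a_l=\frac\kappa{|u_lv_l|}\,a_{(w^{(l)},u_l,v_l)},\qquad
\chi_l=\frac{(\nu-\hat u_l)(\nu-\hat v_l)}{\sqrt{\hat u_l\hat v_l}}.
$$
These polynomials are real, $\chi_l\to\chi=(\nu-1)^2$ and
$a_l\to\chi^2a$.

We lift every $(\alpha',\beta')\in E$ to a pair $(\alpha_l,\beta_l)$
of genus $g+2$ with the spectral polynomial $a_l$. Put
$\alpha_l=\chi_l\alpha'$. On the unit circle
$|\nu-u_l|^2/|u_l|>|\nu-\hat u_l|^2$, and similarly for $v_l$. Also
$\kappa|a_{w^{(l)}}|-|\alpha'|^2\to|\beta'|^2>0$ there, uniformly on
$E$. Hence for large $l$ the real polynomial $d_l=a_l-\nu\alpha_l^2$
satisfies $\nu^{-g-2}d_l>0$ on the circle.

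We have $d_l\to\chi^2\beta'\beta'^\sharp$. So $d_l$ has $g$ roots near
those of $\beta$, their $g$ mirror images, and four roots near $1$, of
which two lie inside the circle. Let $\beta_l$ have as its roots the
first $g$ and these two. Normalize it by $\beta_l\beta_l^\sharp=d_l$
and $\beta_l(0)/\beta'(0)>0$. We obtain continuous maps
$\Lambda_l:(\alpha',\beta')\mapsto(\alpha_l,\beta_l)$, which converge
uniformly on $E$ to multiplication by $\chi$.

Multiplication by $\chi$ does not change $J$, so $J\circ\Lambda_l\to
J$ uniformly on $E$. By Brouwer's theorem, for large $l$ there is
$e_l\in E$ with $J(\Lambda_l(e_l))=J_0$. Necessarily
$e_l\to(\alpha,\beta)$. The potentials $\xi_l$ of the pairs
$\Lambda_l(e_l)$ converge to $\chi\xi$, and $\oo_{\chi\xi}=\oo_\xi$ by
(\ref{scalar}). By Proposition \ref{dpw}(iii) and Remark \ref{rkJ},
$\oo_\xi$ is the $k$-limit of the solutions $\oo_{\xi_l}$. These give
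tori by Proposition \ref{close}.
\end{proof}

\subsection{Description of all limits}

\begin{proof}[Proof of Theorem \ref{converse}]
Sufficiency follows from Theorem \ref{main}. Suppose now that
$f_j\circ\vp_j\to f$. On any compact set $\vp_j$ is eventually a local
diffeomorphism. We parametrize the tori so that $\vp_j$ preserves the
orientation and (\ref{forms}) holds, with solutions $\oo_j$ on $\C$.

Up to a fixed factor, $(d\vp_j)^2$ is the Hopf differential of
$f_j\circ\vp_j$. So these forms converge to a multiple $Q$ of the Hopf
differential of $f$, which is holomorphic and not identically zero. A
zero of $Q$ would have a non-zero winding number, while $d\vp_j$ does
not vanish. Hence $Q=(d\vp)^2$ for a local diffeomorphism
$\vp:S\to\C$. After changes $z\mapsto\pm z+\op{const}$ we have
$\vp_j\to\vp$. Thus on the domain $\Omega_0=\vp(S)$ the maps $f_j$ and
the functions $\oo_j$ converge with all derivatives to some $\tilde f$
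and $\oo$, and $f=\tilde f\circ\vp$.

Let $\Omega$ be the union of $\Omega_0$ and the interiors of all
Jordan curves in $\Omega_0$. It is simply connected, and is exhausted
by Jordan domains $D$ with smooth boundaries in $\Omega_0$. Equation
(\ref{sg}) implies the Pohozaev identity
$$
\partial_{\bar z}(z\,\oo_z^2)+2\,\partial_z(z\cosh2\oo)=2\cosh2\oo.
$$
So $\int_D\cosh2\oo_j$ is an integral over $\partial D$, and is
bounded in $j$.

Let $F_j$ be the extended frames. The maps
$N_j=iF_j\sigma F_j^{-1}|_{\la=1}:\C\to S^2$ are harmonic, being Gauss
maps of CMC surfaces. By (\ref{frame}) the complex linear and
antilinear parts of $dN_j$ have the norms $2e^{\pm\oo_j}$. Thus the
energies of $N_j$ are locally bounded in $\Omega$. By the compactness
and removable singularity theorems of \cite{SU}, a subsequence
converges smoothly off a discrete set to a harmonic map $N$, which is
smooth on all of $\Omega$.

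The product of the two norms for $N$ equals $4$ everywhere, by
continuity. So neither of them vanishes, and $\oo$ extends to a smooth
solution of (\ref{sg}) on $\Omega$. By Bonnet's theorem $\tilde f$
extends to a normalized immersion of $\Omega$.
\end{proof}

\subsection{Applications}

The two theorems give at once the following local statement.

\begin{cor}
Let $S\subset M$ be a connected surface of constant mean curvature $H$
that is not totally umbilic. A point of $S$ has a neighborhood that is
a limit of tori if and only if it is not an umbilic. At such a point,
for every $k$, some immersed torus of mean curvature $H$ has contact
of order $k$ with $S$. \hfill$\square$
\end{cor}

So a pointwise relation between finitely many differential invariants,
be it an equation or an inequality, that holds on all tori must hold
at all non-umbilic points of all surfaces with the same mean curvature.

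Minimal surfaces in $\R^3$ appear if we let the mean curvature vary.

\begin{cor}
Let $f:\Omega\to\R^3$ be a conformal minimal immersion of a simply
connected domain with constant non-zero Hopf differential. Then $f$ is
the limit, with all derivatives on compact sets, of tori whose mean
curvatures tend to zero.
\end{cor}

\begin{proof}
The Gauss equation for the forms $\mathrm I=4e^{2u}|dz|^2$,
$\mathrm{II}=H\cdot\mathrm I-4\op{Re}dz^2$ is
$$
u_{z\bar z}+H^2e^{2u}-e^{-2u}=0.
$$
After a linear change of $z$, the immersion $f$ gives a solution $u_0$
with $H=0$. Exhaust $\Omega$ by a continuous increasing family of
smooth Jordan domains. Dirichlet eigenvalues are strictly monotone in
the domain. So the Dirichlet problem for the linearization
$\partial_z\partial_{\bar z}+2e^{-2u_0}$ is uniquely solvable on all
but countably many of them. On such a domain the implicit function
theorem gives solutions $u_H\to u_0$ as $H\to0$. Apply Theorem
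\ref{main} to the corresponding immersions and take a diagonal
sequence.
\end{proof}

For instance, the whole Enneper surface and the universal covers of
all members of the catenoid--helicoid family are limits of rescaled
CMC tori.

\appendix
\section{Basics from the theory of loop groups}\label{A}

We use two known theorems.

{\bf 1.} {\em Iwasawa decomposition} \cite{Mc}, see also \cite{BP}.
Let $0<r<1$. Every smooth twisted loop $\{|\la|=r\}\to SL(2,\C)$ is
uniquely a product $FB$ of smooth twisted loops with the following
properties. The loop $F$ extends holomorphically to $r<|\la|<1/r$ and
is unitary for $|\la|=1$. The loop $B$ extends holomorphically to
$|\la|<r$, and $B(0)$ is diagonal and positive. The factors depend
smoothly on the loop.

If the loop represents an element $g\in\G$, then $F=gB^{-1}$ extends
to the punctured disc and, by reflection, to $\C^*$. This gives
(\ref{iw}). The result does not depend on $r$, because by Liouville's
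theorem $\U\cap\G^+$ consists of constants.

{\bf 2.} {\em Existence of holomorphic frames} \cite{DPW}. Let
$F:\Omega\to\U$ be an extended frame on a simply connected plane
domain. Then there is a smooth twisted map
$B:\Omega\times\{|\la|<1\}\to SL(2,\C)$, holomorphic in $\la$, such
that $FB$ is holomorphic in $z$.

\medskip
We also need an estimate near the identity that is uniform in the radius.

\begin{prop}\label{near}
There are absolute constants $\ve_0,C>0$ with the following property.
Let $r<\frac12$, let $g\in\G$ be holomorphic for $0<|\la|\le2r$, and
suppose $|g-I|\le\ve\le\ve_0$ for $r/2\le|\la|\le2r$. Then in
{\rm(\ref{iw})} we have $|B(0)-I|\le C\ve$.
\end{prop}

\begin{proof}
We use the Banach algebra norm $\|\sum X_j\la^j\|=\sum|X_j|r^j$. By
Cauchy's inequalities $\|g-I\|\le3\ve$. For a twisted traceless $X$ put
$$
X'=\sum_{j<0}\bigl(X_j\la^j-\bar X_j^T\la^{-j}\bigr)+i\op{Im}X_0,
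\qquad X''=X-X'.
$$
Since $r<1$, we have $\|X'\|\le2\|X\|$. So the map
$X\mapsto\log(e^{X'}e^{X''})$ is defined on a ball, and has a bounded
second derivative there, with the radius and the bound independent of
$r$. Its differential at $0$ is the identity. By the inverse function
theorem $g=e^{X'}e^{X''}$ with $\|X\|=O(\ve)$.

The second factor is holomorphic for $|\la|<r$, and its value at $0$
is diagonal and positive. The first is holomorphic for $r<|\la|<1/r$,
continuous up to the boundary and unitary on the unit circle. As above
it extends to $\C^*$. By uniqueness $B=e^{X''}$.
\end{proof}

\end{document}
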